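# Two thirds of the zeros of a linear combination of Dirichlet L-functions are simple and on the critical line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that more than 67.25% of the zeros of any linear combination of Dirichlet $L$-functions with a functional equation of Riemann's type are simple and lie on the critical line. The proportion does not depend on the number of terms, and the result covers every function of degree one in the extended Selberg class. For three or more terms the best known proportion was below $10^{-8}$. We also show that for every $a\ne0$ more than 83.62% of the $a$-points of $\zeta(s)$ are simple. Finally, we prove positive-proportion forms of the theorems of Hejhal and of Çiçek, Gonek and Kirila on values at zeta zeros, with no spacing hypothesis.

## 1. Introduction

### Previous results

A linear combination of $L$-functions with a common functional equation, such as the Davenport–Heilbronn function, generally violates the Riemann hypothesis. Montgomery conjectured that almost all of its zeros nevertheless lie on the critical line. For a combination of $N\ge2$ Dirichlet $L$-functions, the following proportions of critical zeros were known.

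| Source | Terms | Proportion | Assumptions |
|---|---|---|---|
| Bombieri–Hejhal [BH] | any $N$ | $1$ | GRH and a spacing hypothesis |
| Bombieri–Hejhal [BH, Theorem C] | $2$ | $0.345$ | GRH |
| Lamzouri [L2] | $2$ | $0.31$ | none |
| Selberg (1998; see [D]) | any $N$ | $c/N^2$ | none |
| Dousselin [D] | $3$ | $4.91\cdot10^{-9}$ | none |
| Dousselin [D] | large $N$ | $2.16\cdot 10^{-6}/(N\log N)$ | none |

For a single $L$-function, an argument of Claude presented by Alpöge and Furman [AF] (see also [L1]) shows that a proportion
$$C_0=\frac32-\frac1{\sqrt2}\cot\frac1{\sqrt2}=0.6725\ldots$$
of the zeros are simple and critical. Somewhat larger constants are known for $\zeta$; see [Kn] and, on RH, [BHB]. The paper [AF] mentions the Davenport–Heilbronn function in passing, but its theorems concern Euler products.

Çiçek, Gonek and Kirila [CGK] study linear combinations $F$ at the zeros $\rho$ of $\zeta$. They obtain a central limit theorem for $\log|L(\rho,\chi)|$ and deduce that $F(\rho)\neq a$ for almost all $\rho$. Besides GRH, they assume that zeros of $\zeta$ and $L(s,\chi)$ never coincide and are rarely close. Hejhal's central limit theorem for $\log|\zeta'(\rho)|$ [H], [C] needs similar hypotheses. Without spacing hypotheses, Laaksonen and Petridis [LP] obtained $L(\rho,\chi_1)\ne L(\rho,\chi_2)$ for $\gg T$ zeros up to height $T$, for distinct prime moduli.

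In November 2026 Alpöge, with Claude, released a Lean-verified proof of GRH for Dirichlet $L$-functions (see [RH]). GRH is not known to imply any of these spacing hypotheses. We use it only where indicated.

### New results

Let $\chi_1,\dots,\chi_N$ be distinct primitive characters, with the trivial character allowed, and put $L_j(s)=L(s,\chi_j)$. Let
$$F(s)=\sum_{j=1}^N D_j(s)L_j(s),$$
where each $D_j\not\equiv0$ is a finite sum $\sum_\nu c_\nu e^{-\lambda_\nu s}$ with real $\lambda_\nu$. For example, $D_j$ may be a nonzero constant. Call $F$ *symmetric* if its zeros of large ordinate in the critical strip are invariant under $s\mapsto1-\bar s$. Put
$$\mathcal N=\frac{T}{2\pi}\log T,\qquad \sigma=\sqrt{\tfrac12\log\log T}.$$

**Theorem 1.** *$F$ has at least $(C_0-o(1))\mathcal N$ simple zeros $\beta+i\gamma$ with $0<\beta<1$ and $T<\gamma\le2T$. If $F$ is symmetric, it has at least $(C_0-o(1))\mathcal N$ simple zeros with $\beta=\frac12$ and $T<\gamma\le2T$.*

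The combinations in the table are symmetric and have $(1+o(1))\mathcal N$ zeros at these heights. By Kaczorowski and Perelli [KP], every function of degree one in the extended Selberg class is a vertical translate of a symmetric $F$, and it has the same zero count. Hence:

**Corollary.** *More than 67.25% of the nontrivial zeros of any function of degree one in the extended Selberg class are simple and on the critical line.*

Garunkštis and Steuding [GS] conjectured that almost all $a$-points of $\zeta$ are simple, and proved that infinitely many are. A positive proportion was obtained conditionally in [GLM].

**Theorem 2.** *For $a\neq0$, the function $F-a$ has at least $\big(C_0+(1-C_0)2^{-N}-o(1)\big)\mathcal N$ simple zeros with $0<\beta<1$ and $T<\gamma\le2T$. In particular, more than 83.62% of the $a$-points of $\zeta$ are simple.*

Let $\Phi$ denote standard Gaussian measure, in any dimension.

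**Theorem 3.** *Let $\rho$ run over the zeros of $L_1$ (for example $\zeta$) with $T<\gamma\le2T$, counted with multiplicity. Let $I$ be an interval.*

*(a) At least $(C_0\Phi(I)-o(1))\mathcal N$ of the $\rho$ satisfy $\sigma^{-1}\log(|L_1'(\rho)|/\log T)\in I$.*

*Given GRH and $N\ge2$, the following also hold.*

*(b) For $j\ge2$, at least $(\frac1{18}\Phi(I)-o(1))\mathcal N$ of the $\rho$ satisfy $\sigma^{-1}\log|L_j(\rho)|\in I$.*

*(c) For every $a\in\mathbb C$, at least $(\frac1{18}-o(1))\mathcal N$ of the $\rho$ satisfy $\sum_{j\ge2}D_j(\rho)L_j(\rho)\ne a$.*

For the bare nonvanishing of a single $L(\rho,\chi)$, Conrey, Ghosh and Gonek [CGG] have the larger proportion $1/3$ on GRH. The conjectured constant in all three theorems is $1$, which we do not reach.

### Method

As in [BH] and [CGK], near most heights one term of $F$ dominates the others. An isolated zero of that term then produces a zero of $F$. The difficulty is that $L_j$ dominates only a fraction $1/N$ of the time, and its isolated zeros might avoid those heights. This is why earlier pair correlation arguments lose about half the constant for $N=2$ and do not extend to general $N$.

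We show that this avoidance cannot happen. Proposition 6 says that a proportion $C_0$ of the zeros of $L_j$ are critical and isolated *even after conditioning on the normalized sizes of all the $L$-functions*.

Several ideas come from earlier work. Weighting a central limit theorem by a statistic of zeros is due to Radziwiłł and Soundararajan [RS], and was developed for $\zeta$ in [FGM]. The unweighted correlations are those of Montgomery, Hejhal and Rudnick–Sarnak (see [RuS]). Lemma 5(a) is a weighted form of the rank–trace inequality of [AF]. Treating close zeros as multiple zeros is an idea used in [L2].

## 2. Set-up

Write $\ell=\log T$ and $e(z)=e^{2\pi iz}$. Let $t$ be uniformly distributed on $[T,2T]$. The symbols $O_P(1)$ and $o_P(1)$ mean bounded in probability and tending to zero in probability as $T\to\infty$. Constants may depend on the $\chi_j$ and $D_j$. Put
$$s(z)=\tfrac12+it+2\pi iz/\ell,\qquad f_j(z)=L_j(s(z)).$$

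Let $Z_j$ be the multiset of $z$ for which $s(z)$ is a nontrivial zero of $L_j$. It is invariant under conjugation, and its real points correspond to critical zeros. A point of $Z_j$ is *$\varepsilon$-isolated* if it is simple and every other point is at distance at least $\varepsilon$ from it. Define $G=(G_1,\dots,G_N)$ by
$$G_j=\frac1\sigma\,\Re\sum_{p\le Y}\frac{\chi_j(p)}{p^{1/2+it}},\qquad Y=T^{1/\log\log T}.$$

We use the mean value theorem [MV] in the form
$$\mathbb E\Big[\sum_{n\le x}u_nn^{-it}\ \overline{\sum_{n\le x}v_nn^{-it}}\Big]=\sum_{n\le x} u_n\bar v_n+O\Big(\frac xT\|u\|_2\|v\|_2\Big).\tag{1}$$

We also use the density theorem of Selberg [T, Theorem 9.19(C)] and Fujii [F]. For some $c\in(0,1]$, uniformly in $\alpha\ge\frac12$, the function $L_j$ has $O(T^{1-c(\alpha-1/2)}\ell)$ zeros with $\beta\ge\alpha$ and $|\gamma|\le3T$. By partial summation and symmetry,
$$\sum_{|\gamma|\le3T}T^{c|\beta-1/2|/2\pi}\ll T\ell .$$
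Hence, for any fixed integrable $b\ge0$ with $b(x)=O(x^{-2})$ at infinity,
$$\mathbb E\sum_{z\in Z_j}e^{c|\Im z|}\,b(\Re z)\ll\int_{\mathbb R}b+o(1),\tag{2}$$
with implied constant independent of $b$. Indeed, each zero has $\mathbb E\,b(\Re z)\le\mathcal N^{-1}\int b$, and the zeros with $|\gamma|>3T$ contribute $o(1)$. In particular,
$$\Theta:=\sum_j\sum_{z\in Z_j}\frac{e^{c|\Im z|}}{1+(\Re z)^2}\qquad\text{satisfies}\qquad\mathbb E\,\Theta\ll1.$$

Finally, let $\mathcal S$ be a multiset of points with ordinates in $(T,2T]$, not depending on $t$. Averaging over $t$ gives
$$\#\mathcal S\ \ge\ \frac{\mathcal N}{2R}\,\mathbb E\,\#\{z:\ |\Re z|\le R,\ s(z)\in\mathcal S\}.\tag{3}$$

## 3. The local size of an L-function

**Lemma 1.** *Fix $R,C\ge1$ and $\varepsilon>0$. Uniformly for $|z|\le R$:*

*(a) $\log|f_j(z)|\le\sigma G_j+o_P(\sigma)$;*

*(b) if $\operatorname{dist}(z,Z_j)\ge\varepsilon$, then $\log|f_j(z)|=\sigma G_j+o_P(\sigma)$;*

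*(c) if $z$ is an $\varepsilon$-isolated point of $Z_j$, then $\log|f_j'(z)|=\sigma G_j+o_P(\sigma)$.*

*Moreover, uniformly for $z=x+iy$ with $|x|\le R$ and $\sqrt\sigma\le y\le C\sigma$:*

*(d) $f_j'(z)/f_j(z)=-2\pi i+o_P(1)$ and $\log|f_j(z)|=\sigma G_j+2\pi y+o_P(\sigma)$.*

*Proof.* We drop the index $j$. Put $\kappa=c/4\pi$ and $X=T^\kappa$, and define
$$M(z)=\sum_{2\le n\le X^2}\frac{\Lambda(n)\chi(n)}{n^{s(z)}\log n}\min\Big(1,\frac{\log(X^2/n)}{\log X}\Big),\qquad J(u)=\frac{e(\kappa u)-e(2\kappa u)}{2\pi i\kappa u^2}.$$
Selberg's unconditional formula for $L'/L$ ([T, Theorem 14.20], [S, Lemma 15]) reads
$$\frac{f'}{f}(z)=M'(z)+\sum_{w\in Z}J(w-z)+O\big(T^{-1}e^{c\Im z/2}\big)\tag{4}$$
for $|\Re z|\le R$ and $\Im z\le R$. The error accounts for the trivial zeros and a possible pole. In this region
$$J(w-z)\ll_R\frac{e^{c|\Im w|}\,e^{c\Im z/2}}{|w-z|(1+|w-z|)}.\tag{5}$$
Also $J(u)+1/u$ is entire. By (1),
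$$\mathbb E|M'(x+iy)|^2\ll\frac1{\ell^2}\sum_{n\le X^2}\frac{\Lambda(n)^2}{n^{1-4\pi y/\ell}}\ll_R\frac1{1+y^2}\qquad(y\le R+1).\tag{6}$$

*The value at $0$.* Put $b(x)=\min(|x|^{-1/2},x^{-2})$. By (4), (5) and (2),
$$\int_0^\infty\Big|\frac{f'}f(-iy)-M'(-iy)\Big|\,dy\ll1+\sum_{w\in Z}e^{c|\Im w|}b(\Re w)=O_P(1).\tag{7}$$
Hence $\log|f(0)|=\Re M(0)+O_P(1)$. By (1),
$$\mathbb E|\Re M(0)-\sigma G|^2\ll1+\sum_{Y<p\le X^2}\frac1p=o(\sigma^2).$$
Therefore $\log|f(0)|=\sigma G+o_P(\sigma)$.

*Parts (a)–(c).* By (6) and the sub-mean-value inequality, $\sup_{|z|\le R}|M'(z)|=O_P(1)$. So (4) and (5) give, uniformly for $|z|\le R$,
$$\frac{f'}f(z)-\sum_{w\in Z,\,|w|\le2R}\frac1{z-w}=M'(z)+O_R(\Theta+1)=O_P(1).$$
By (2), the sum has $O_P(1)$ terms and $\sum_{|w|\le2R}\big|\log|w|\big|=O_P(1)$. Integrating from $0$ to $z$ gives
$$\log|f(z)|=\sigma G+\sum_{w\in Z,\,|w|\le2R}\log|z-w|+o_P(\sigma).$$
This proves (a) and (b). For (c), subtract the term of the isolated point and let $z$ tend to it.

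*Part (d).* Put $H=\sqrt\sigma$. By (2), with probability $1-o(1)$ no $w\in Z$ has $|\Re w|\le2R$ and $|\Im w|\ge H-1$. The sum in (4) is then $O_R(e^{-cH/2}\Theta)$ on the half-strip $|x|\le R$, $y\le-H$. By (6) and the sub-mean-value inequality, the supremum of $|M'|^2$ on that half-strip has mean $O_R(1/H)$. So $f'/f=o_P(1)$ there.

For $|x|\le R$ and $0\le y\le C\sigma$, the functional equation and Stirling's formula give
$$\frac{f'}f(z)=-2\pi i+O(1/\ell)+\overline{\frac{f'}f(\bar z)}.$$
This proves the first claim. By (6) and (7), $\log|f(-iH)|=\log|f(0)|+O_P(H)$. The functional equation gives $\log|f(iH)|=\log|f(-iH)|+O(H)$. Integrating $f'/f$ from $iH$ proves the second claim. ∎

**Lemma 2.** *Uniformly for $|z|\le\sigma^2$, we have $\log|D_j(s(z))|=o_P(\sigma)$ and $\frac d{dz}\log D_j(s(z))=o_P(1)$.*

*Proof.* The functions $u\mapsto D_j(\frac12+im+iu)$ on $[0,1]$, for $m\in\mathbb Z$, lie in the family obtained from the case $m=0$ by multiplying the coefficients by arbitrary unimodular numbers. This family is compact in the uniform norm and consists of nonzero analytic functions.

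The measure of $\{u:|g(u)|\le\eta\}$ therefore tends to $0$ with $\eta$, uniformly for $g$ in the family. Otherwise some limit function would vanish on a set of positive measure. So $|D_j(s(0))|\ge1/\sigma$ with probability $1-o(1)$. The lemma follows because $D_j$ and $D_j'$ are bounded in the critical strip and $\sigma^3=o(\ell)$. ∎

## 4. Local statistics of zeros are independent of G

Fix $0<\lambda<1$, and fix $\delta>0$ with $\lambda+3\delta<1$ and $2\pi\delta\le c$. Fix an even Schwartz function $\omega\ge0$ with $\int\omega=1$ whose transform $\hat\omega(\alpha)=\int\omega(x)e(-\alpha x)\,dx$ is supported in $[-\delta,\delta]$. For large $R$ put
$$r=R-\sqrt R,\qquad h(z)=\int_{-r}^r\omega(z-u)\,du,\qquad\text{so that}\qquad\hat h(\alpha)=\hat\omega(\alpha)\frac{\sin2\pi r\alpha}{\pi\alpha}.$$
Then $h$ is entire, $h(\bar z)=\overline{h(z)}$, and $0\le h\le1$ on $\mathbb R$. We have $\omega(x+iy)\ll_m e^{c|y|}(1+|x|)^{-m}$ for every $m$, and $\int_{\mathbb R}\omega(z-u)\,du=1$ for every complex $z$. Hence
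$$h(x+iy)-\mathbf 1_{[-r,r]}(x)\ll_m e^{c|y|}\big(1+\big||x|-r\big|\big)^{-m}.\tag{8}$$
We always let $T\to\infty$ before $R\to\infty$. Define
$$S_j(\xi)=\sum_{z\in Z_j}h(z)e(\xi z),\qquad K(\xi,\xi')=\int_{\mathbb R}|\alpha|\,\hat h(\alpha-\xi)\,\hat h(\alpha+\xi')\,d\alpha .$$

**Lemma 3.** *Let $Q$ be a polynomial on $\mathbb R^N$ and let $0\le m\le3$. Let $\xi_1,\dots,\xi_m\in[-\lambda,\lambda]$ have sum $0$. Then, boundedly in the $\xi_i$,*
$$\mathbb E\Big[Q(G)\prod_{i=1}^mS_{j_i}(\xi_i)\Big]\longrightarrow\int Q\,d\Phi\cdot\mathbb E\prod_{i=1}^m\big(\hat h(\xi_i)+W_i\big).$$
*Here the $W_i$ are centred, jointly Gaussian complex variables with $\mathbb E\,W_iW_{i'}=\mathbf 1_{j_i=j_{i'}}K(\xi_i,\xi_{i'})$.*

*Proof.* The explicit formula [IK, Theorem 5.12], which does not require GRH, and Stirling's formula give
$$S_j(\xi)=\hat h(\xi)-\Pi_j(\xi)-\overline{\Pi_j(-\xi)}+O_R(1/\ell),$$
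where
$$\Pi_j(\xi)=\frac1\ell\sum_n\frac{\Lambda(n)\chi_j(n)}{n^{1/2+it}}\,\hat h\Big(\frac{\log n}\ell-\xi\Big).$$

First consider the model in which the $p^{-it}$ are independent and uniform on the unit circle. There $G_j$ and $\Pi_j(\xi)$ are sums over $p$ of independent centred terms. These terms are uniformly $o(1)$ and have bounded total variance. So all moments are bounded, and all joint cumulants of order at least three tend to zero.

For $j\ne k$ the character $\chi_j\bar\chi_k$ is nonprincipal. The prime number theorem in progressions therefore gives the following covariances in the model:

- $\mathbb E\,G_jG_k\to\mathbf 1_{j=k}$;
- $\mathbb E\,\big(\Pi_j(\xi)+\overline{\Pi_j(-\xi)}\big)\big(\Pi_k(\xi')+\overline{\Pi_k(-\xi')}\big)\to\mathbf 1_{j=k}K(\xi,\xi')$;
- $\mathbb E\,G_k\Pi_j(\xi)\ll_R(\sigma\ell)^{-1}\sum_{p\le Y}(\log p)/p\to0$.

This proves the formula in the model.

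For the true average, expand the product without the error terms. Each resulting term is one Dirichlet polynomial times the conjugate of another. Since $m\le3$ and $\sum\xi_i=0$, the positive $\xi_i$ sum to at most $\lambda$ and the negative ones to at least $-\lambda$. Both polynomials therefore have length at most $T^{\lambda+3\delta}Y^{\deg Q}=o(T)$.

Their coefficient norms are bounded, because the squared norms are moments in the model. By (1), the true mean equals the model mean plus $o(1)$. By (1) and Cauchy–Schwarz every such term is also bounded in $L^1$, so the errors $O_R(1/\ell)$ contribute $o(1)$. ∎

Let $\psi\ge0$ be bounded, even and supported in $[-\lambda/2,\lambda/2]$, with $\int\psi=1$. Put $v_z(u)=\sqrt{\psi(u)}\,e(uz)\in L^2(\mathbb R)$. Then $\|v_x\|=1$ for real $x$, and $\|v_z\|\le e^{\pi|\Im z|}$ in general. Write $vw^*$ for the operator $g\mapsto\langle g,w\rangle v$. For a conjugation-invariant multiset $Z$ define the self-adjoint operator
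$$A(Z)=\sum_{z\in Z}h(z)\,v_zv_{\bar z}^*.$$
Put $A_j=A(Z_j)$; this sum converges in trace norm. The kernel of $A_j$ is $\sqrt{\psi(u)\psi(v)}\,S_j(u-v)$, and $\operatorname{tr}A_j=S_j(0)$. Under GRH, $A_j\ge0$.

**Lemma 4.** *Let $\mathcal B\subset\mathbb R^N$ be a Borel set with $\Phi(\partial\mathcal B)=0$. Then $\mathbb P(G\in\mathcal B)\to\Phi(\mathcal B)$. For each variable $W$ below,*
$$\mathbb E[\mathbf 1_{G\in\mathcal B}W]\to 2Rw\,\Phi(\mathcal B),$$
*where $w=w(R)$ does not depend on $\mathcal B$ and behaves as follows as $R\to\infty$.*

*(a) For $W=\operatorname{tr}A_j^2$, we have $w\to C(\psi):=\int\psi^2+\iint|u-v|\psi(u)\psi(v)\,du\,dv$.*

*(b) Under GRH, for $W=\operatorname{tr}A_jA_k$ with $j\ne k$, we have $w\to\int\psi^2$.*

*(c) Under GRH, for $\psi=\lambda^{-1}\mathbf 1_{[-\lambda/2,\lambda/2]}$ and $W=\operatorname{tr}A_j(2-A_j)^2$, we have $\limsup w\le5+\lambda^{-2}-4C(\psi)$.*

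*Proof.* Write the traces as integrals of products of the $S_j$. Lemma 3 shows that $\mathbb E[Q(G)W]\to2Rw\int Q\,d\Phi$ for every polynomial $Q$, with $w$ independent of $Q$. In each case $W\ge0$. So $\mathcal B\mapsto\mathbb E[\mathbf 1_{G\in\mathcal B}W]$ is a positive measure whose moments converge to those of $2Rw\Phi$. By the method of moments it converges weakly. The same applies to $W=1$.

It remains to find $w$. We have
$$\lim_{T\to\infty}\mathbb E\operatorname{tr}A_jA_k=\iint\psi(u)\psi(v)\Big(\hat h(u-v)^2+\mathbf 1_{j=k}K(u-v,v-u)\Big)du\,dv.$$
The function $\hat h^2/2r$ is $\hat\omega^2$ times a Fejér kernel, so it is an approximate identity supported in $[-\delta,\delta]$. This gives (a) and (b).

For (c), Lemma 3 gives $\lim_{T\to\infty}\mathbb E\operatorname{tr}A_j^3=\operatorname{tr}U^3+3\operatorname{tr}UV$. Here $U=\int h(x)v_xv_x^*\,dx$, and $V$ has kernel
$$\sqrt{\psi(u)\psi(u')}\iint\psi(v)\,|\alpha|\,\hat h(\alpha+v-u)\,\hat h(\alpha+v-u')\,d\alpha\,dv.$$
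Plancherel's theorem gives $0\le U\le\lambda^{-1}$, and $\operatorname{tr}U=2r$. Also $V\ge0$, and $\operatorname{tr}V=2R(\lambda/3+o(1))$ as in (a). Thus the limiting mean of $\operatorname{tr}A_j^3$ is at most $2R(\lambda^{-2}+1+o(1))$. Since $W=4\operatorname{tr}A_j-4\operatorname{tr}A_j^2+\operatorname{tr}A_j^3$, part (c) follows. ∎

## 5. Two trace inequalities

**Lemma 5.** *Let $Z$ be a conjugation-invariant multiset with $n<\infty$ elements, and put $A=A(Z)$.*

*(a) The number $n_1$ of simple real points of $Z$ satisfies*
$$n_1\ge4\operatorname{tr}A-2n-\operatorname{tr}A^2.$$

*(b) Suppose $Z$ is real. Let $\tilde Z$ be another finite real multiset and put $B=A(\tilde Z)$. Then, counting with multiplicity,*
$$\#\{x\in Z:x\notin\tilde Z\}\ge\tfrac73\operatorname{tr}A-\tfrac76n-\tfrac16\operatorname{tr}A^2-\tfrac23\operatorname{tr}AB-\tfrac13\operatorname{tr}B(2-B)^2.$$

*Proof.* (a) Write $A=P+Q$, where $P$ comes from the simple real points. Then $P\ge0$, and both the rank and the trace of $P$ are at most $n_1$.

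A multiple real point contributes a nonnegative operator of rank at most one. A nonreal conjugate pair contributes an operator of the form
$$vw^*+wv^*=\tfrac12(v+w)(v+w)^*-\tfrac12(v-w)(v-w)^*.$$
So $Q$ has at most $(n-n_1)/2$ positive eigenvalues.

Let $Q=Q_+-Q_-$ be the decomposition into positive and negative parts. Since $Q_+Q_-=0$ and $\operatorname{tr}PQ_+\ge0$,
$$\operatorname{tr}A^2\ge\operatorname{tr}(P-Q_-)^2+\operatorname{tr}Q_+^2.$$
The operator $P-Q_-$ has at most $n_1$ positive eigenvalues. Apply $x^2\ge2x-1$ to these and $x^2\ge2x$ to its other eigenvalues. Apply $x^2\ge4x-4$ to the positive eigenvalues of $Q_+$. We obtain
$$\operatorname{tr}A^2\ge2\operatorname{tr}(P-Q_-)-n_1+4\operatorname{tr}Q_+-2(n-n_1)\ge4\operatorname{tr}A-2\operatorname{tr}P+n_1-2n.$$
Now use $\operatorname{tr}P\le n_1$.

(b) Let the real number $x$ have multiplicities $m$ in $Z$ and $\tilde m$ in $\tilde Z$. Put
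$$\eta=1-h(x),\qquad a=\langle Av_x,v_x\rangle\ge(1-\eta)m,\qquad b=\langle Bv_x,v_x\rangle\ge(1-\eta)\tilde m.$$
We claim that
$$\tfrac16m(7-a-4b)-\tfrac13\tilde m(2-b)^2\le m\mathbf 1_{\tilde m=0}+\tfrac76\eta m.\tag{9}$$
This is immediate if $m=0$ or $\tilde m=0$. Otherwise $\tilde m(2-b)^2\ge(2-b)^2\ge3-2b$, so the left side is at most
$$\tfrac16\big(m(3-a)-2\big)+\tfrac23(m-1)(1-b).$$
Here $a\ge\min(m,3)-3\eta$, which gives $m(3-a)\le2+3\eta m$. Also $1-b\le\eta$. This proves (9).

Multiply (9) by $h(x)\le1$ and sum over distinct $x$. We have
$$\sum hm=\operatorname{tr}A,\quad\sum hma=\operatorname{tr}A^2,\quad\sum hmb=\operatorname{tr}AB,\quad\sum\eta m=n-\operatorname{tr}A.$$
By Cauchy–Schwarz, $(2-b)^2\le\|(2-B)v_x\|^2$, so $\sum h\tilde m(2-b)^2\le\operatorname{tr}B(2-B)^2$. The result follows. ∎

## 6. Isolated zeros, conditionally on G

Let $I_j$ be the number of real $\varepsilon$-isolated points of $Z_j$ in $[-R,R]$. Let $I_{jk}$ be the number of points of $Z_j\cap[-R,R]$, with multiplicity, at distance at least $\varepsilon$ from $Z_k$.

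**Proposition 6.** *Let $\mathcal B$ be as in Lemma 4 and let $\eta>0$. Let $R$ be sufficiently large and $\varepsilon$ sufficiently small in terms of $R$. Then, for any events $\Omega=\Omega_T$ with $\mathbb P(\Omega)\to1$,*
$$\liminf_{T\to\infty}\mathbb E[\mathbf 1_\Omega\mathbf 1_{G\in\mathcal B}\,I_j]\ge2R\big(C_0\Phi(\mathcal B)-\eta\big).\tag{10}$$
*Under GRH we also have, for $j\ne k$,*
$$\liminf_{T\to\infty}\mathbb E[\mathbf 1_\Omega\mathbf 1_{G\in\mathcal B}\,I_{jk}]\ge2R\big(\tfrac1{18}\Phi(\mathcal B)-\eta\big).\tag{11}$$

*Proof.* Fix $\lambda$, $\omega$ and $\psi$ as in Section 4. All estimates below hold for $T$ large in terms of $R$ and $\varepsilon$. Put
$$\mathcal E=\Omega\cap\{G\in\mathcal B\}\cap\{\Theta\le R\},\qquad\text{so that}\qquad\mathbb P(\mathcal E)=\Phi(\mathcal B)+O(1/R).$$

*Step 1: counting points.* Let $n$ be the number of $z\in Z_j$ with $|\Re z|\le R$. Lemma 3 gives $\mathbb E(\operatorname{tr}A_j-2r)^2\to K(0,0)\ll\log R$. By (8) and (2), $\mathbb E|n-\operatorname{tr}A_j|\ll\sqrt R$. Hence
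$$\mathbb E|\operatorname{tr}A_j-2R|+\mathbb E|n-2R|\ll\sqrt R.\tag{12}$$

*Step 2: truncation and rounding.* Discard the points of $Z_j$ with $|\Re z|>R$. Round the real and imaginary parts of the remaining points to the nearest multiple of $\sqrt\varepsilon$, breaking ties towards $0$. This gives a conjugation-invariant multiset $Z_j^\flat$ with $n$ elements. We claim that on $\mathcal E$, in trace norm,
$$\|A_j-A(Z_j^\flat)\|_1\le R^{-7}.\tag{13}$$

On $\mathcal E$, every $x+iy\in Z_j$ satisfies $e^{c|y|}\le R(1+x^2)$. For $|x|>R$ this gives $e^{2\pi|y|}\ll|x|^{6\pi/c}$, and we also have $|x|-r\ge\sqrt{|x|}$. By (8) with $m$ large, the discarded points contribute
$$\ll\sum_{|x|>R}e^{c|y|}|x|^{-11}\ll R^{-9}\Theta\le R^{-8}.$$
There are $O(R^3)$ remaining points, and they lie in a compact set depending only on $R$. Rounding them changes the operator by $O_R(\sqrt\varepsilon)$. This proves (13).

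Call $z\in Z_j$ with $|\Re z|\le R$ *exceptional* if $\Re z$ is within $\varepsilon$ of $\pm R$ or of $\sqrt\varepsilon(\mathbb Z+\frac12)$. By (2), the expected number of exceptional points is $O(R\sqrt\varepsilon)=O(1)$.

*Step 3: proof of (10).* Suppose $z$ rounds to a simple real point of $Z_j^\flat$. Then $\bar z$ rounds to the same point, so $z$ is real and simple. No other retained point lies in its rounding cell. Thus $z$ is $\varepsilon$-isolated unless it is exceptional.

By Lemma 5(a) and (13), on $\mathcal E$ the number of such $z$ is at least
$$4\operatorname{tr}A_j-2n-(1+R^{-7})\operatorname{tr}A_j^2-1.$$
Take expectations over $\mathcal E$. Use (12) for the first two terms. Since $\operatorname{tr}A_j^2\ge0$, in the third term we may enlarge $\mathcal E$ to $\{G\in\mathcal B\}$ and apply Lemma 4(a). The left side of (10) is therefore at least
$$2R\big(2-C(\psi)\big)\Phi(\mathcal B)-o(R).$$

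Take the Montgomery–Taylor function, with $\psi$ proportional to $\cos(\sqrt2u)$ on $[-\lambda/2,\lambda/2]$. On this interval $\psi(u)+\int|u-v|\psi(v)\,dv$ is even and has zero second derivative, so it is constant. Evaluating at $u=\lambda/2$ gives
$$C(\psi)=\frac\lambda2+\frac1{\sqrt2}\cot\frac\lambda{\sqrt2}.$$
This tends to $2-C_0$ as $\lambda\to1$. Choosing $\lambda$ close to $1$, and then $R$ large, proves (10).

*Step 4: proof of (11).* Assume GRH. Take $\psi=\lambda^{-1}\mathbf 1_{[-\lambda/2,\lambda/2]}$, so that $\int\psi^2=1/\lambda$ and $C(\psi)=1/\lambda+\lambda/3$. Apply Lemma 5(b) to $Z_j^\flat$ and $Z_k^\flat$.

A non-exceptional point of $Z_j$ whose rounding is not in $Z_k^\flat$ is counted by $I_{jk}$. On $\mathcal E$ the trace norms of $A_j$ and $A_k$ are $O(R^2\Theta)=O(R^3)$. By (13), replacing the rounded operators by $A_j$ and $A_k$ changes each trace in Lemma 5(b) by $O(1)$.

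The last three traces there are nonnegative, so we may take expectations as in Step 3. By (12) and Lemma 4, the left side of (11) is at least
$$2R\,\Phi(\mathcal B)\Big(\frac76-\frac{C(\psi)}6-\frac2{3\lambda}-\frac{5+\lambda^{-2}-4C(\psi)}3\Big)-o(R).$$
As $\lambda\to1$, the bracket tends to $\frac76-\frac29-\frac23-\frac29=\frac1{18}$. ∎

## 7. Proofs of the theorems

In each proof we fix $\eta>0$ and finitely many sets $\mathcal B$. We then choose $R$ and $\varepsilon<1$ so that Proposition 6 holds for all of them. Finally, we choose events $\Omega$ with $\mathbb P(\Omega)\to1$ on which $T+1\le t\le2T-1$ and on which Lemmas 1 and 2 hold with uniform $o(\cdot)$ errors. Lemma 1 is used with parameters $R+1$ and $\varepsilon/2$.

### Proof of Theorem 1

For $\theta>0$ let
$$\mathcal B_j=\{g\in\mathbb R^N:\ g_j>g_k+\theta\text{ for all }k\ne j\}.$$
These sets are disjoint. Choose $\theta$ so that $\sum_j\Phi(\mathcal B_j)\ge1-\eta$.

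Work on $\Omega\cap\{G\in\mathcal B_j\}$, and let $x$ be a point counted by $I_j$. On the circle $|z-x|=\varepsilon/2$, Lemma 1(a),(b) and Lemma 2 give
$$|D_j(s(z))f_j(z)|=e^{\sigma(G_j+o(1))},\qquad\sum_{k\ne j}|D_k(s(z))f_k(z)|\le e^{\sigma(G_j-\theta+o(1))}.$$
By Lemma 2, $D_j(s(z))$ does not vanish in the disc. Rouché's theorem shows that $F(s(z))$ has exactly one zero in $|z-x|<\varepsilon/2$, counted with multiplicity. That zero is therefore simple. If $F$ is symmetric, its conjugate is a zero in the same disc, so it is real.

The discs for different $x$ are disjoint. By (3) and (10), the number of zeros of the required kind is at least
$$\frac{\mathcal N}{2R}\sum_j\mathbb E[\mathbf 1_\Omega\mathbf 1_{G\in\mathcal B_j}I_j]\ge\big(C_0(1-\eta)-N\eta-o(1)\big)\mathcal N.$$
Let $\eta\to0$. ∎

### Proof of Theorem 2

With $\mathcal B_j$ as above, put
$$\mathcal B_j^+=\mathcal B_j\cap\{g_j>\theta\},\qquad\mathcal B_j^-=\mathcal B_j\cap\{-C<g_j<-\theta\}.$$
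Choose $\theta$ small and $C$ large so that
$$\sum_j\Phi(\mathcal B_j^+)\ge1-2^{-N}-\eta,\qquad\sum_j\Phi(\mathcal B_j^-)\ge2^{-N}-\eta.$$

On $\Omega\cap\{G\in\mathcal B_j^+\}$, the $j$th term also dominates $a$ on the circles used above. So $F(s(z))-a$ has at least $I_j$ simple zeros with $|\Re z|\le R+1$.

On $\Omega\cap\{G\in\mathcal B_j^-\}$ we use the $a$-points lying to the left of the critical line, a family found by Selberg for $\zeta$ on RH. Consider the rectangle $|x|\le R$, $\sqrt\sigma\le y\le C\sigma$. By Lemma 1(d) and Lemma 2, the $j$th term of $F$ dominates throughout it. So $F(s(z))$ has an analytic logarithm $\Psi$ there, with
$$\Psi'(z)=-2\pi i+o(1),\qquad\Re\Psi(z)=\sigma G_j+2\pi y+o(\sigma).$$

For each $x$, the function $\Re\Psi(x+iy)$ has positive derivative in $y$ and passes from below $\log|a|$ to above it. The set where $\Re\Psi=\log|a|$ is therefore a smooth graph $y=y(x)$ over $[-R,R]$. Along this graph
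$$\frac d{dx}\Psi(x+iy(x))=\Psi'\cdot(1+iy'(x))$$
is continuous, purely imaginary and of modulus at least $2\pi-o(1)$. Hence $\Im\Psi$ is monotone along the graph and meets $\arg a+2\pi\mathbb Z$ at least $2R-2$ times. Each such point is a zero of $F(s(z))-a$, and it is simple because $\Psi'\neq0$.

Now apply (3) with $R+1$ in place of $R$, together with (10) and Lemma 4. The number of simple zeros of $F-a$ in the stated region is at least
$$\big(C_0(1-2^{-N})+2^{-N}-O(\eta+1/R)-o(1)\big)\mathcal N.$$
Since $\eta$ and $1/R$ can be arbitrarily small, the first assertion follows. For $\zeta$, the total number of $a$-points with $T<\gamma\le2T$ is $(1+o(1))\mathcal N$ by Landau's formula (see [GS]), and $(1+C_0)/2=0.83625\ldots$. ∎

### Proof of Theorem 3

Let $I'$ be a compact interval in the interior of $I$.

(a) Take $\mathcal B=\{g:g_1\in I'\}$. We have $f_1'(z)=2\pi i\ell^{-1}L_1'(s(z))$. By Lemma 1(c), on $\Omega\cap\{G\in\mathcal B\}$ every point counted by $I_1$ gives a zero with the required property. Apply (3) and (10), then let $\eta\to0$ and let $I'$ increase to the interior of $I$.

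(b) Argue in the same way with $\mathcal B=\{g:g_j\in I'\}$, using $I_{1j}$, Lemma 1(b) and (11).

(c) For $j\ge2$ let
$$\mathcal B_j=\{g:\ |g_j|>\theta,\ \ g_j>g_k+\theta\text{ for all }k\ge2\text{ with }k\ne j\}.$$
These sets are disjoint, and their total measure exceeds $1-\eta$ for small $\theta$. On $\Omega\cap\{G\in\mathcal B_j\}$, let $x$ be a point counted by $I_{1j}$ and put $\rho=s(x)$. By Lemmas 1 and 2,
$$\Big|\sum_{k\ge2}D_k(\rho)L_k(\rho)\Big|=e^{\sigma(G_j+o(1))}.$$
This is nonzero, and it is either greater than $e^{\theta\sigma/2}$ or less than $e^{-\theta\sigma/2}$. So it differs from $|a|$ when $T$ is large. Sum (11) over $j$, apply (3), and let $\eta\to0$. ∎
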